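\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{te}{Theorem}
\newtheorem{nle}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cl}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\frn}{\mathfrak{n}}
\newcommand{\frk}{\mathfrak{k}}
\newcommand{\vl}{\vec{\lambda}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\conv}{\operatorname{conv}}

\begin{document}

\title{Transformations by coweights and saturation\\ for simply laced groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, for any simply laced group, a tensor product of three irreducible representations whose highest weights lie in the eigencone contains a trivial, minuscule or adjoint representation. This is exact saturation when the center acts nontrivially. When the center acts trivially it is the Kapovich--Millson conjecture up to one root, $E_8$ included. We deduce a formula for the least component of a triple tensor product.
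\end{abstract}

\section{Introduction}

Let $G$ be a simple, simply connected complex group with maximal compact subgroup $K$. It is classical that three coadjoint orbits of $K$, through dominant weights $\lambda_1,\lambda_2,\lambda_3$, contain elements with sum zero exactly when
\begin{equation}\label{cone}
(V_{N\lambda_1}\otimes V_{N\lambda_2}\otimes V_{N\lambda_3})^G\neq0\quad\text{for some }N\geq1 .
\end{equation}
Schubert calculus describes these triples by linear inequalities \cite{BK}. The saturation problem asks what (\ref{cone}) implies for $N=1$.

The center gives an obstruction to invariants: $\sum\lambda_i$ has to lie in the root lattice $Q$. Kapovich and Millson conjectured that for simply laced $G$ there is no other obstruction \cite{KM1}. This holds for $SL_n$ by Knutson and Tao \cite{KT}, for $Spin(8)$ by \cite{KKM}, and for $Spin(10)$ and $Spin(12)$ by \cite{Ki}. A recent preprint proves it for all $Spin(2n)$ \cite{OAI}. For $E_6$, $E_7$ and $E_8$, the general theorem of \cite{KM2} gives invariants after multiplying the weights by $36$, $144$ and $3600$ respectively.

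This article has two aims. The first is the following theorem, in which the weights are not dilated and need not be regular.

\begin{te}\label{main}
Let $G$ be simply laced and assume (\ref{cone}).
\begin{enumerate}
\item If $\sum\lambda_i\notin Q$, then $V_{\lambda_1}\otimes V_{\lambda_2}\otimes V_{\lambda_3}$ contains the minuscule representation with the same central character.
\item If $\sum\lambda_i\in Q$, then $V_{\lambda_1}\otimes V_{\lambda_2}\otimes V_{\lambda_3}$ contains the trivial or the adjoint representation. In particular, $V_{\lambda_1+\alpha}\otimes V_{\lambda_2}\otimes V_{\lambda_3}$ has an invariant for some $\alpha$ which is zero or a root, with $\lambda_1+\alpha$ dominant.
\end{enumerate}
\end{te}

Part (1) is best possible. Part (2) falls short of the conjecture: we do not exclude that in type $E$ the adjoint representation occurs without the trivial one.

The second aim is to drop the hypothesis (\ref{cone}). Theorem \ref{least} finds the least component of a triple tensor product by rounding the point of its moment polytope nearest to the origin. The answer is exact unless that point is orthogonal to a subsystem $E_6$, and in that case a component is found within one root of the lower bound. For two factors the least component is the one found by Parthasarathy, Ranga Rao and Varadarajan \cite{PRV}.

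Here is the method. Belkale's transformation formulas \cite{Bel} come from multiplying a curve in $G/P$ by $z^x$, where $x$ is a minuscule coweight. We apply such a transformation to the trivial bundle on $\PP^1$ at three points, using the $\lambda_i$ themselves as coweights. Section 4 shows that the tensor product has an invariant if and only if the transformed bundle can be trivial. This allows us to pass from a root subsystem to $G$, and so to assume that the solutions of the eigenvalue problem have only central symmetries. Section 3 produces invariants under that assumption, by extending a section from a single point of the moduli space. Section 5 combines the two.

For $GL_n$, a criterion close to that of Section 4, in terms of Fuchsian equations with rational solutions, is due to Crawley-Boevey \cite{CB}. Determinantal invariants were used to prove saturation in \cite{DW}. The passage from a subsystem to $G$ extends the PRV theorem of Kumar and Mathieu; see \cite{MPR} for another extension. The Frobenius argument of Section 3 follows Mehta and Ramanathan (see \cite{BrK}). The preprint \cite{OAI} is needed only for $D_n$ with $n\geq7$, and for $E_8$, where we use the cases $D_7$ and $D_8$.

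\section{Some representation theory}

\subsection{Notation}

Let $R$ be a simply laced root system, possibly reducible or empty, with $(\alpha,\alpha)=2$ for all roots. Let $Q\subset P$ be its root and weight lattices and $W$ its Weyl group. Let $G\supset B\supset T$ be the simply connected group, a Borel subgroup and a maximal torus. The form identifies $P$ with the cocharacter lattice of the adjoint torus, and $P_{\mathbb R}$ with a subspace of $i\frk$.

For $\gamma\in P$, we write $V_\gamma$ for the irreducible representation with extremal weight $\gamma$. We call $\gamma$ {\em minuscule} if it is a shortest vector of $\gamma+Q$. In particular $0$ is now minuscule. The minuscule vectors in a coset form one $W$-orbit.

\begin{nle}\label{norm}
A minuscule weight of a system of rank $r$ has $|\gamma|^2\leq r/2$. Equality forces $R=rA_1$, with $\gamma$ nonzero on every factor.
\end{nle}
\begin{proof}
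The nonzero values are $k(n+1-k)/(n+1)$ for $A_n$, $1$ and $n/4$ for $D_n$, $4/3$ for $E_6$, and $3/2$ for $E_7$.
\end{proof}

For a subsystem $R'\subset R$ we write $\gamma=\gamma'+\gamma^\perp$, with $\gamma'$ in the span of $R'$ and $\gamma^\perp$ orthogonal to it. A {\em Levi} subsystem is the intersection of $R$ with a linear subspace.

\subsection{Solutions and reductions}

Let $\vl=(\lambda_1,\lambda_2,\lambda_3)\in P_{\mathbb R}^3$. A {\em solution} for $\vl$ is a triple $A_i\in K\cdot\lambda_i$ with $A_1+A_2+A_3=0$. Let $\Gamma(R)$ be the set of triples having a solution. It is closed and $W^3$-invariant. Its dominant part is a rational polyhedral cone, whose integral points are the triples satisfying (\ref{cone}).

\begin{defi}
A triple in $\Gamma(R)$ is {\em free} if the stabilizer in $K$ of each of its solutions is the center. A {\em reduction} of $\vl$ to a subsystem $R'$ is a choice of $\mu_i\in W\lambda_i$ with
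$$(\mu_1+\mu_2+\mu_3)^\perp=0,\qquad(\mu_1',\mu_2',\mu_3')\in\Gamma(R').$$
\end{defi}

We shall use the following facts.

\begin{enumerate}
\item[(a)] A solution fixed by $s\in K$ lies in the centralizer of $s$, and so gives a reduction to the root system of that centralizer. A solution with infinite stabilizer gives a reduction to a proper Levi subsystem.
\item[(b)] If some solution for $\vl$ has finite stabilizer, then $\vl$ is interior to $\Gamma(R)$. Indeed, the map $(k_i)\mapsto\sum k_i\cdot\lambda_i$ is a submersion there.
\item[(c)] Freeness is an open condition in $P_{\mathbb R}^3$. This follows from (b) and compactness, since there are only finitely many centralizers up to conjugacy.
\item[(d)] Let $\vl$ be dominant and integral. It defines an ample line bundle $L_{\vl}$ on a product $X_{\vl}$ of three partial flag varieties. By the Kempf--Ness theorem, the closed orbits in $X_{\vl}^{ss}$ are the orbits of solutions, and their stabilizers are the complexifications of the compact ones.
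\end{enumerate}

\subsection{Two quoted theorems}

\noindent{\bf Saturation in types $A$ and $D$} \cite{KT,KKM,Ki,OAI}. {\em Suppose that all components of $R$ have type $A$ or $D$. If $\vl\in\Gamma(R)$ is integral and $\sum\lambda_i\in Q$, then $V_{\lambda_1}\otimes V_{\lambda_2}\otimes V_{\lambda_3}$ has an invariant.}

\medskip

\noindent{\bf The converse of Mazur's inequality} \cite{Ga}. {\em Let $R'$ be a Levi subsystem, $\nu\in P$ and $\gamma\in\nu+Q$. If $\gamma^\perp=\eta^\perp$ for some $\eta\in\conv(W\nu)$, then $\gamma+Q(R')$ contains a weight of $V_\nu$.}

\section{Algebraic geometry of triples of flags}

The purpose of this section is to prove the following.

\begin{te}\label{free}
If $\vl$ is integral and free, and $\sum\lambda_i\in Q$, then $V_{\lambda_1}\otimes V_{\lambda_2}\otimes V_{\lambda_3}$ has an invariant.
\end{te}

\subsection{The quotient}

Take the $\lambda_i$ dominant. By (d), the closed orbits in $X_{\vl}^{ss}$ are free $G_{ad}$-orbits, and hence all orbits are. So $X_{\vl}^{ss}/G$ is smooth and projective. Since $\sum\lambda_i\in Q$, the bundle $L_{\vl}$ descends to an ample line bundle on it.

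Let $X^\circ$ be the preimage of $X_{\vl}^{ss}$ in $X=(G/B)^3$, and put $Y=X^\circ/G$. This is a smooth projective variety, fibered in flag varieties over $X_{\vl}^{ss}/G$. Some equivariant line bundle on $X$ descends to an ample bundle on $Y$.

Let $L$ be the pullback to $Y$ of the descent of $L_{\vl}$. All its sufficiently high powers are globally generated. Invariant sections of an ample bundle extend from the semistable locus, so it is enough to prove that $H^0(Y,L)\neq0$.

\subsection{Relative position}

Indices are taken modulo $3$. Let $O_w\subset(G/B)^2$ be the orbit of pairs in relative position $w$. For $\mathbf w=(w_1,w_2,w_3)$ put
$$X_{\mathbf w}=\{(B_1,B_2,B_3)\in X^\circ:(B_i,B_{i+1})\in O_{w_i}\text{ for all }i\}.$$
Write $\frb_i$ for the Lie algebra of $B_i$ and $\frn_i$ for its nilradical. On $X^\circ$ we have $\frb_1\cap\frb_2\cap\frb_3=0$.

\begin{nle}\label{trans}
The map $X^\circ\to\prod_i(G/B)^2$, $(B_i)_i\mapsto(B_i,B_{i+1})_i$, is transverse to $\prod_i O_{w_i}$. Thus $X_{\mathbf w}$ is smooth, and its conormal vectors are the triples $(a_i-a_{i-1})_i$ with $a_i\in\frn_i\cap\frn_{i+1}$.
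\end{nle}
\begin{proof}
The cotangent space of $G/B$ at $B_i$ is $\frn_i$. The conormal vectors of $O_{w_i}$ are the pairs $(a_i,-a_i)$ with $a_i\in\frn_i\cap\frn_{i+1}$. Three of them pull back to $(a_i-a_{i-1})_i$. If this vanishes, then $a_1=a_2=a_3$ lies in $\bigcap\frb_i=0$.
\end{proof}

The function $m$ in the next proof is the analogue of the formal monodromy of Stokes data.

\begin{nle}\label{corner}
Some connected component of some $X_{\mathbf w}$ is a single $G$-orbit.
\end{nle}
\begin{proof}
Choose a nonempty $X_{\mathbf w}$ with $\sum\ell(w_i)$ minimal. It is closed in $X^\circ$. Let $Z$ be a connected component, so that $Z/G$ is connected and projective.

For $\gamma\in P$ let $L^{(i)}_\gamma$ be the corresponding line bundle on the $i$th factor. On $O_{w_i}$ there is an equivariant isomorphism
\begin{equation}\label{iso}
L^{(i)}_\gamma\cong L^{(i+1)}_{w_i^{-1}\gamma}.
\end{equation}
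Put $w=w_1w_2w_3$. We claim that $w$ fixes no nonzero weight.

Suppose that $w\gamma_1=\gamma_1\neq0$, and put $\gamma_{i+1}=w_i^{-1}\gamma_i$. Let $U$ be the unipotent radical of $B$. The isomorphism (\ref{iso}) gives an invariant invertible function $m_i$ on the preimage of $O_{w_i}$ in $(G/U)^2$, homogeneous of degree $(\gamma_i,-\gamma_{i+1})$. The product $m=m_1m_2m_3$ has degree zero in each factor. It is therefore a function on $Z/G$, and is constant.

Fix a point of $(G/U)^3$ over $Z$. The cotangent space of $G/U$ at a point over $B_i$ is $\frb_i$. Extend $d\log m_i$ to a covector on $(G/U)^2$. By invariance it has the form $(h_i,-h_i)$ with $h_i\in\frb_i\cap\frb_{i+1}$. Since $\gamma_i\neq0$, we have $h_i\notin\frn_i$.

As $dm=0$, the covector $(h_i-h_{i-1})_i$ is conormal to $Z$. By Lemma \ref{trans} it equals $(a_i-a_{i-1})_i$ for some $a_i\in\frn_i\cap\frn_{i+1}$. Then $h_i-a_i$ is independent of $i$, and is a nonzero element of $\bigcap\frb_i$. This contradiction proves the claim.

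Composing the three isomorphisms (\ref{iso}), we see that $L^{(1)}_{\gamma-w^{-1}\gamma}$ is equivariantly trivial on $Z$. By the claim, the weights $\gamma-w^{-1}\gamma$ form a subgroup of finite index in $P$. So every equivariant line bundle on $X$ is equivariantly torsion on $Z$. One of them descends to an ample bundle on $Z/G$, and hence $Z/G$ is a point.
\end{proof}

\subsection{Extending a section from a point}

Let $f$ be an element of a regular local ring of characteristic $p$, with regular parameters $t_1,\dots,t_d$. Say that $f$ has {\em property $(*)$} if
$$f^{p-1}\equiv c\,(t_1\cdots t_d)^{p-1}\pmod{t_1^p,\dots,t_d^p}\qquad\text{for a unit }c.$$
This says that $f^{p-1}$ generates the socle of the quotient by the Frobenius power of the maximal ideal. So it is unaffected by changing the parameters or by multiplying $f$ by a unit. It passes to products of functions in separate sets of variables.

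Let $\sigma^+$ and $\sigma^-$ be the sections of $L_\rho$ on $G/B$ which vanish on the complements of the open $B$-orbit and of the open $B^-$-orbit. The Schubert cell $C_w=BwB/B$ has a Kazhdan--Lusztig neighbourhood $C_w\times N_w$. In it, $\sigma^+$ is a unit times a function $f_w$ on the affine space $N_w$.

\begin{nle}\label{star}
In characteristic $p$, the function $f_w$ has property $(*)$ at the origin.
\end{nle}
\begin{proof}
The section $(\sigma^+\sigma^-)^{p-1}$ defines a Frobenius splitting of $G/B$ compatible with all Schubert varieties \cite[Theorem 2.3.1]{BrK}. Work at a point of $C_w$ where $\sigma^-\neq0$, and let $t_1,\dots,t_d$ be coordinates on $N_w$. Compatibility means that $f_w^{p-1}$ lies in the ideal generated by the $t_j^p$ and $(t_1\cdots t_d)^{p-1}$. The induced splitting of $C_w$ is not zero, so $f_w^{p-1}$ does not lie in the ideal generated by the $t_j^p$.
\end{proof}

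\begin{proof}[Proof of Theorem \ref{free}]
Pull back the invariant section of $L_\rho\boxtimes L_\rho$ by the three projections $X\to(G/B)^2$, and take the product. This is an invariant section of $K_X^{-1}$. It descends to a section $\sigma$ of $K_Y^{-1}$.

Let $x$ lie in the orbit found in Lemma \ref{corner}, and let $y\in Y$ be its image. By Lemma \ref{trans}, a neighbourhood of $x$ maps smoothly to $\prod N_{w_i}$, and the fiber over the origin is locally the orbit of $x$. A slice transverse to this orbit is therefore \'etale both over $\prod N_{w_i}$ and over $Y$. On the slice, $\sigma$ is a unit times $f_{w_1}f_{w_2}f_{w_3}$.

Spread these data out over a finitely generated ring, and reduce at a general closed point, of characteristic $p$. We may assume that $h^0(L)$ is unchanged and that high powers of $L$ remain globally generated. By Lemma \ref{star}, the local equation of $\sigma$ has property $(*)$ at $y$.

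By duality for the Frobenius map $F$, the section $\sigma^{p-1}$ defines a map $\tau:F_*\mathcal O_Y\to\mathcal O_Y$. Property $(*)$ gives $\tau(a)(y)^p=c\,a(y)$ with $c\neq0$. Iterating and tensoring with $L$, we obtain maps
$$H^0(Y,L^{p^e})\longrightarrow H^0(Y,L)$$
which preserve nonvanishing at $y$. For large $e$, the left side contains a section not vanishing at $y$. Hence $H^0(Y,L)\neq0$.
\end{proof}

\section{The transformed bundle}

Let $z_1,\dots,z_s$ be distinct points of $\PP^1$, and let $\gamma_1,\dots,\gamma_s$ be cocharacters of $G_{ad}$, not necessarily in one torus. Let $E(\gamma_1,\dots,\gamma_s)$ be the $G_{ad}$-bundle obtained from the trivial bundle by regluing at $z_i$ with $(z-z_i)^{-\gamma_i}$.

If all the $\gamma_i$ lie in $P$, this bundle depends only on $\xi=\sum\gamma_i$, and we call it $E_\xi$. By Grothendieck's theorem, every bundle is isomorphic to some $E_\xi$, with $\xi$ unique up to $W$.

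\begin{defi}
Let $\vl$ be integral. A weight $\xi$ is {\em attainable} for $\vl$ if $E(\gamma_1,\gamma_2,\gamma_3)\cong E_\xi$ for some cocharacters $\gamma_i$ conjugate to $\lambda_i$.
\end{defi}

An attainable weight lies in $\sum\lambda_i+Q$.

\begin{nle}\label{transfer}
Let $R'\subset R$ be a subsystem and $\mu_i\in W\lambda_i$. If $\xi'$ is attainable for $(\mu_1',\mu_2',\mu_3')$ in $R'$, then $\xi'+(\sum\mu_i)^\perp$ is attainable for $\vl$.
\end{nle}
\begin{proof}
Subsystems of a simply laced system are closed. So there is a connected reductive subgroup $H\subset G_{ad}$ of maximal rank with root system $R'$. Take $H$-conjugates $\gamma_i$ of $\mu_i$ whose images in the adjoint group of $H$ give the bundle $E_{\xi'}$. The resulting $H$-bundle comes from a cocharacter $\xi$ whose projection is $\xi'$. The degrees of the line bundles attached to characters of $H$ show that $\xi^\perp=(\sum\mu_i)^\perp$.
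\end{proof}

\begin{te}\label{theta}
Let $\vl$ be integral.
\begin{enumerate}
\item If $\xi$ is attainable for $\vl$, then $V_\xi\subset V_{\lambda_1}\otimes V_{\lambda_2}\otimes V_{\lambda_3}$.
\item If $V_{\lambda_1}\otimes V_{\lambda_2}\otimes V_{\lambda_3}$ has an invariant, then $0$ is attainable for $\vl$.
\end{enumerate}
\end{te}

\subsection{An invariant which detects triviality}

We use the Frenkel--Kac construction \cite{FK} of the level one modules $\mathcal H_{\gamma+Q}$ of the affine Lie algebra of $\frg$. The module $\mathcal H_{\gamma+Q}$ contains an extremal vector $e^\gamma$, which generates a copy of $V_\gamma$ under $\frg$. The orbit of the line $\mathbb Ce^\gamma$ under the loop group is a component of the affine Grassmannian of $G_{ad}$, with $\mathbb Ce^\gamma$ corresponding to $z^{-\gamma}$.

Suppose that $\lambda_1+\dots+\lambda_s\in Q$, and let $\mathcal A=\mathcal O(\PP^1-\{z_1,\dots,z_s\})$. The correlation function of the vertex operators is a linear form $\mathcal B$ on $\bigotimes\mathcal H_{\lambda_i+Q}$, invariant under $\frg\otimes\mathcal A$. Up to a nonzero constant,
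\begin{equation}\label{corr}
\mathcal B(e^{\mu_1}\otimes\dots\otimes e^{\mu_s})=
\begin{cases}\prod_{i<j}(z_i-z_j)^{(\mu_i,\mu_j)}&\text{if }\sum\mu_i=0,\\ 0&\text{otherwise.}\end{cases}
\end{equation}
Its restriction $\Theta$ to $\bigotimes V_{\lambda_i}$ is $G$-invariant.

\begin{nle}\label{detect}
For $g_i\in G$, we have $\Theta(\bigotimes g_ie^{\lambda_i})\neq0$ if and only if the bundle $E(g_1\lambda_1,\dots,g_s\lambda_s)$ is trivial.
\end{nle}
\begin{proof}
Let the bundle be $E_\xi$. Then an element of $G_{ad}(\mathcal A)$ moves the lines $\mathbb Cg_ie^{\lambda_i}$ to torus fixed points of the affine Grassmannians. Since $G_{ad}(\mathcal A)=T_{ad}(\mathcal A)G(\mathcal A)$, an element of $G(\mathcal A)$ moves them to lines $\mathbb Ce^{\mu_i}$ with $\sum\mu_i=\xi$.

The group $G(\mathcal A)$ is generated by root subgroups, so it preserves the kernel of $\mathcal B$. Now apply (\ref{corr}).
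\end{proof}

\begin{proof}[Proof of Theorem \ref{theta}(1)]
Suppose that $E(\gamma_1,\gamma_2,\gamma_3)\cong E_\xi$, and take a fourth point, say $z_4=0$. Near $z_4$ we have two trivializations: the original one, and one adapted to the torus structure of $E_\xi$. Choose $\gamma_4$ so that, in the fiber at $z_4$, it equals $-\xi$ in the second trivialization.

In that trivialization the new regluing is by $u(z)z^{\xi}$, where $u(0)=1$. Choose a Borel subgroup containing the torus for which $\xi$ is dominant. Write $u=u_+b_-$, with $u_+$ in its unipotent radical and $b_-$ in the opposite Borel subgroup. Then $z^{-\xi}b_-z^\xi$ is regular at $0$, so we may replace $u$ by $u_+$.

It follows that $E(\gamma_1,\dots,\gamma_4)$ has a Borel reduction whose torus bundle has degree zero. As $H^1(\PP^1,\mathcal O)=0$, it is trivial. By Lemma \ref{detect}, the form $\Theta$ is nonzero on $V_{\lambda_1}\otimes V_{\lambda_2}\otimes V_{\lambda_3}\otimes V_\xi^*$.
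\end{proof}

\subsection{Nonvanishing of the invariant}

\begin{proof}[Proof of Theorem \ref{theta}(2)]
Write the hypothesis as $V_\nu\subset V_\lambda\otimes V_\mu$, with $\lambda,\mu,\nu$ dominant. Let $\alpha_i$ be the simple roots, and put
$$l_i=(\lambda,\alpha_i),\qquad m_i=(\mu,\alpha_i),\qquad v=\lambda+\mu-\nu.$$
Take the three points to be $0,1,\infty$. By Lemma \ref{detect} it is enough to show that $\Theta\neq0$.

{\em Residues.} The Chevalley generator $f_i$ is the residue of the vertex operator of $e^{-\alpha_i}$. Let $\mathbf i=(i_1,\dots,i_n)$ be a word with $\sum\alpha_{i_k}=v$. By (\ref{corr}), the number $\Theta(f_{i_n}\cdots f_{i_1}e^\lambda\otimes e^\mu\otimes e^{-\nu})$ is a nonzero multiple of
$$I(\mathbf i)=\operatorname{Res}_{t_n}\cdots\operatorname{Res}_{t_1}\ \prod_{k<k'}(t_{k'}-t_k)^{(\alpha_{i_k},\alpha_{i_{k'}})}\prod_kt_k^{-l_{i_k}}(1-t_k)^{-m_{i_k}},$$
expanded in the region $|t_1|\ll\dots\ll|t_n|\ll1$. We need one word with $I(\mathbf i)\neq0$. We may assume that $v\neq0$.

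{\em Quiver varieties.} Let $\Pi$ be the preprojective algebra of the Dynkin diagram, with simple modules $S_i$. Let $P_\lambda$ be the projective cover of $\bigoplus S_i^{l_i}$, and let $J_\mu$ be the injective hull of $\bigoplus S_i^{m_i}$.

Let $\mathfrak M(v)$ be Nakajima's quiver variety with framing $\lambda$, for the stability condition that the framing generates. Let $\mathcal V_i$ be its tautological bundles. Its projective Lagrangian subvariety $\mathfrak L(v)$ parametrizes the quotients of $P_\lambda$ of dimension vector $v$.

By \cite[\S10]{Na}, $\bigoplus_vH_{top}(\mathfrak L(v))$ is the irreducible module $V_\lambda$. The generator $f_i$ acts, up to sign, by the Hecke correspondence $\mathfrak P_i\subset\mathfrak M(v)\times\mathfrak M(v+\alpha_i)$. In particular, the classes $[\mathbf i]=f_{i_n}\cdots f_{i_1}[\mathrm{pt}]$ span $H_{top}(\mathfrak L(v))$. We claim that
\begin{equation}\label{segre}
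\int_{[\mathbf i]}\ \prod_ic(\mathcal V_i^*)^{-m_i}=\pm I(\mathbf i).
\end{equation}

To see this, consider the tautological complex on $\mathfrak M(v)$,
$$\mathcal V_i\xrightarrow{\ a\ }\mathcal O^{l_i}\oplus\bigoplus_{j\sim i}\mathcal V_j\xrightarrow{\ b\ }\mathcal V_i,$$
in which $b$ is surjective. The variety $\mathfrak P_i$ parametrizes the one-dimensional quotients $\mathcal L$ of $\ker b$ which kill the image of $a$. It is thus the zero scheme of a section of $\mathcal V_i^*\otimes\mathcal L$ on a projective bundle over $\mathfrak M(v)$, and it is smooth of the expected dimension \cite[\S5]{Na}.

The Chern roots of the new bundle at the vertex $i$ are the old ones together with $t=c_1(\mathcal L)$. By the projective bundle formula, the pushforward to $\mathfrak M(v)$ of a polynomial $g(t)$ is the coefficient of $t^{-1}$, in the expansion at $t=\infty$, of
$$g(t)\,t^{-l_i}\prod_j\ \prod_x(t-x)^{(\alpha_i,\alpha_j)}.$$
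Here $x$ runs over the Chern roots of $\mathcal V_j$. Applying this $n$ times gives (\ref{segre}).

{\em Positivity.} The components of the varieties of $\Pi$-modules form the crystal $B(\infty)$ \cite{KS}. The functions $\varepsilon_i$ and $\varepsilon_i^*$ are the generic multiplicities of $S_i$ in the top and in the socle. The multiplicity of $V_\nu$ in $V_\lambda\otimes V_\mu$ is the number of elements of weight $-v$ with $\varepsilon_i\leq l_i$ and $\varepsilon_i^*\leq m_i$ for all $i$. Hence some module of dimension vector $v$ is both a quotient of $P_\lambda$ and a submodule of $J_\mu$. Let $Z$ be a component of $\mathfrak L(v)$ containing such a quotient.

The bundle $\mathcal E=\bigoplus(\mathcal V_i^*)^{m_i}$ on $Z$ has fiber $\operatorname{Hom}_\Pi(M,J_\mu)$ at the quotient $M$. So it is a subbundle of the trivial bundle with fiber $\operatorname{Hom}_\Pi(P_\lambda,J_\mu)$. A general point of $\mathcal E$ is an injective map $M\to J_\mu$, and then $M$ is recovered as the image of $P_\lambda\to J_\mu$. Thus the map
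$$\PP(\mathcal E)\to\PP(\operatorname{Hom}_\Pi(P_\lambda,J_\mu))$$
is generically injective. The degree of its image is $\int_Zc(\mathcal E)^{-1}$, which is therefore positive.

Since $[Z]$ is a linear combination of the classes $[\mathbf i]$, formula (\ref{segre}) shows that some $I(\mathbf i)$ is nonzero.
\end{proof}

\section{Saturation}

In this section $\vl$ is integral, and $\omega$ is the dominant minuscule weight with $\sum\lambda_i+\omega\in Q$.

We begin with a remark. Suppose that $0$ is attainable for $(\mu_1,\mu_2,\mu_3+y)$, where $\mu_i\in W\lambda_i$ and $y\in W\omega$. Removing $y$ from the third cocharacter changes the trivial bundle by one modification of minuscule type $-y$, and any such modification of the trivial bundle is $E_{-y}$. Therefore
\begin{equation}\label{remove}
0\text{ attainable for }(\mu_1,\mu_2,\mu_3+y)\ \Longrightarrow\ -\omega\text{ attainable for }\vl.
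\end{equation}

\subsection{Levi subsystems of types $A$ and $D$}

\begin{nle}\label{round}
Let $R'$ be a Levi subsystem whose components have type $A$ or $D$. Let $\mu_i\in W\lambda_i$ and $\eta\in\conv(W\omega)$ satisfy
$$(\mu_1+\mu_2+\mu_3+\eta)^\perp=0,\qquad(\mu_1',\mu_2',\mu_3'+\eta')\in\Gamma(R').$$
Then $-\omega$ is attainable for $\vl$.
\end{nle}
\begin{proof}
We use induction on the rank of $R'$. By the converse of Mazur's inequality, there is $y\in W\omega$ with $\sum\mu_i+y\in Q(R')$. Move $\eta$ along the segment to $y$. It stays in $\conv(W\omega)$, and $\eta^\perp$ does not change.

Suppose first that $(\mu_1',\mu_2',\mu_3'+y')\in\Gamma(R')$. This is automatic when $R'$ is empty. Saturation in types $A$ and $D$ and Theorem \ref{theta}(2) show that $0$ is attainable for this triple. We conclude by Lemma \ref{transfer} and (\ref{remove}).

Otherwise the segment contains a point $\eta_1$ for which $(\mu_1',\mu_2',\mu_3'+\eta_1')$ is on the boundary of $\Gamma(R')$. By (a) and (b) of Section 2.2, this triple has a reduction to a proper Levi subsystem of $R'$. The reduction is given by three elements of $W(R')$. Apply them to $\mu_1$, to $\mu_2$, and to the pair $(\mu_3,\eta_1)$. The hypotheses of the lemma then hold for the smaller subsystem.
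\end{proof}

\subsection{Free triples}

\begin{prop}\label{rigid}
If $\vl$ is free, then the minuscule weight $-\omega$ is attainable for $\vl$.
\end{prop}
\begin{proof}
We may assume that $R$ is irreducible. If $\omega=0$, apply Theorems \ref{free} and \ref{theta}(2). If $R$ has type $A$ or $D$, apply Lemma \ref{round} with $R'=R$ and $\eta=0$. There remain $E_6$ and $E_7$ with $\omega\neq0$.

Take the $\lambda_i$ dominant, and put $\vl(t)=(\lambda_1,\lambda_2,\lambda_3+t\omega)$. If $\vl(1)$ is free, we conclude by Theorem \ref{free}, Theorem \ref{theta}(2) and (\ref{remove}).

Otherwise let $t_0\in(0,1]$ be the first value for which $\vl(t)$ is not free. Then $\vl(t_0)\in\Gamma(R)$. The number $t_0$ is rational, because the existence of a reduction to a given subsystem is a rational polyhedral condition. For $t>0$ the triples $\vl(t)$ are ample classes on one and the same product of flag varieties.

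{\em Stabilizers at $t_0$.} Let $S\subset G$ be the stabilizer of a solution $x_0$ for $\vl(t_0)$. We claim that $S=Z(G)$ if $S$ is finite, and that $S=Z(G)\cdot\mathbb G_m$ if $S$ has rank one.

Let $N$ be the slice representation at $x_0$. Let $\chi$ be the character of $S$ on the fiber of the line bundle given by $\omega$ on the third factor. We use the local description of variation of quotients which comes from Luna's slice theorem \cite{Th}. For rational $t$ slightly less than $t_0$, the semistable locus is modelled near $x_0$ on $G\times_SN^{ss}$, where $N^{ss}$ is the semistable locus for $\chi^{-1}$. As $\vl(t)$ is free, $N^{ss}$ is nonempty and all its points have stabilizer $Z(G)$.

If $\chi$ is trivial on the identity component $S^\circ$, then $0\in N^{ss}$, and so $S=Z(G)$. If $S$ has rank one, then $\chi$ is therefore nontrivial on $S^\circ$. This forces $S^\circ=\mathbb G_m$, central in $S$. The set $N^{ss}$ then consists of the vectors with a nonzero component in the $S^\circ$-weight spaces of one fixed sign. Given $s\in S$, choose an eigenvector of $s$ in one of these weight spaces. It is fixed by $sa$ for some $a\in S^\circ$, so $sa\in Z(G)$. This proves the claim.

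{\em The Levi subsystem.} Since $\vl(t_0)$ is not free, some stabilizer is infinite. The centralizer of a maximal torus of that stabilizer gives a reduction to a proper Levi subsystem $R'$. The reduction has the form $(\mu_1,\mu_2,\mu_3+t_0y)$, with $\mu_i\in W\lambda_i$ and $y\in W\omega$. If some such $R'$ has only components of types $A$ and $D$, then Lemma \ref{round} applies with $\eta=t_0y$.

In the remaining case $R=E_7$, $R'=E_6$, and all infinite stabilizers have rank one. Every solution of the reduced triple is a solution for $\vl(t_0)$ fixed by the center of the Levi subgroup. By the claim, the reduced triple is free for $E_6$.

Let $h\in W\omega$ be orthogonal to $R'$, so that $|h|^2=3/2$. We have
$$\Big(\sum\mu_i,h\Big)=-t_0(y,h),\qquad\Big(\sum\mu_i,h\Big)\in\tfrac12+\mathbb Z,\qquad(y,h)\in\{\pm\tfrac12,\pm\tfrac32\}.$$
So either $t_0=1$, or $t_0=1/3$ and $y=\pm h$.

If $t_0=1$, the reduced triple is integral, with sum in $Q(E_6)$. By Theorems \ref{free} and \ref{theta}(2), $0$ is attainable for it. We conclude by Lemma \ref{transfer} and (\ref{remove}).

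If $t_0=1/3$, then $y'=0$, and $(\mu_1',\mu_2',\mu_3')$ is a free integral triple for $E_6$. The proposition has already been proved for $E_6$. By Lemma \ref{transfer}, some attainable $\xi$ has
$$|\xi|^2\leq\tfrac43+\tfrac19|h|^2=\tfrac32 .$$
Such a $\xi$ is minuscule.
\end{proof}

\subsection{The general case}

\begin{prop}\label{attain}
Let $R$ be irreducible and $\vl\in\Gamma(R)$. Then $-\omega$ is attainable for $\vl$, except possibly when $R$ has type $E$ and $\omega=0$. In that case zero or a root is attainable.
\end{prop}
\begin{proof}
Types $A$ and $D$ are covered by Lemma \ref{round}, so let $R=E_r$. By repeated use of (a) of Section 2.2, there is a reduction $(\mu_i)$ to a subsystem $R'$ for which $(\mu_i')$ is free. The subsystem may be empty. By Proposition \ref{rigid} and Lemma \ref{transfer}, a minuscule weight $\xi$ of $R'$ is attainable for $\vl$. By Lemma \ref{norm}, $|\xi|^2\leq r/2$.

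The squared lengths in a nontrivial coset of $Q$ lie in $\frac43+2\mathbb Z$ for $E_6$ and in $\frac32+2\mathbb Z$ for $E_7$. Those in $Q$ are even. This proves the proposition unless $r\in\{7,8\}$ and $|\xi|^2=r/2$.

In that case $R'=\{\pm\gamma_1,\dots,\pm\gamma_r\}$ with the $\gamma_j$ orthogonal, and every $(\sum\mu_i,\gamma_j)$ is odd. A root $\alpha\notin R'$ satisfies $\sum_j(\alpha,\gamma_j)^2=4$. So after renumbering and changing signs,
$$\alpha=\tfrac12(\gamma_1+\gamma_2+\gamma_3+\gamma_4).$$
Thus $R'$ and $\alpha$ generate a subsystem $R''=D_4+(r-4)A_1$. The triple $(\mu_i)$ lies in $\Gamma(R'')$, and the projection of $\sum\mu_i$ to the factor $D_4$ lies in its root lattice.

Apply Lemma \ref{round} to the root system $R''$, and then apply Lemma \ref{transfer}. We obtain an attainable weight of squared length $(r-4)/2$. It is minuscule if $r=7$, and a root if $r=8$.
\end{proof}

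\begin{proof}[Proof of Theorem \ref{main}]
Combine Proposition \ref{attain} with Theorem \ref{theta}(1). For the last assertion, note that every component of $V_{\lambda_1}\otimes\frg$ has highest weight $\lambda_1+\alpha$, with $\alpha$ zero or a root.
\end{proof}

\section{Reformulation: the least component}

Now let $R$ be irreducible, and let $\lambda_1,\lambda_2,\lambda_3$ be any dominant integral weights. The dominant elements of $K\cdot\lambda_1+K\cdot\lambda_2+K\cdot\lambda_3$ form a convex polytope, the moment polytope. Let $\beta$ be its point nearest to the origin, and let $R_\beta$ be the set of roots orthogonal to $\beta$. Condition (\ref{cone}) says that $\beta=0$. Projections are now taken with respect to $R_\beta$.

\begin{te}\label{least}
The coset $\sum\lambda_i+Q$ contains weights $\xi$ with $\xi^\perp=\beta$. Let $\xi$ be a shortest one.
\begin{enumerate}
\item $\xi$ is a weight of every component of $V_{\lambda_1}\otimes V_{\lambda_2}\otimes V_{\lambda_3}$.
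\item If $R_\beta$ has no component of type $E$ orthogonal to $\xi$, then $V_\xi$ occurs. It is then the least component in the dominance order.
\item If $R_\beta$ has such a component, and $\alpha$ is one of its roots, then $V_\xi$ or $V_{\xi+\alpha}$ occurs.
\end{enumerate}
\end{te}
\begin{proof}
We use Kirwan's stratification of $X_{\vl}$ by the norm of the moment map \cite{Kir}. At a minimum we may take $A_1+A_2+A_3=\beta$, and the $A_i$ commute with $\beta$. This gives $\mu_i\in W\lambda_i$ with
$$\Big(\sum\mu_i\Big)^\perp=\beta,\qquad(\mu_1',\mu_2',\mu_3')\in\Gamma(R_\beta).$$
The weights in the statement form the coset $\sum\mu_i+Q(R_\beta)$. The shortest ones are those whose projection $\xi'$ is minuscule for $R_\beta$.

The system $R_\beta$ has at most one component of type $E$. So (2), apart from its last sentence, and (3) follow from Proposition \ref{attain}, Lemma \ref{transfer} and Theorem \ref{theta}(1). The last sentence of (2) follows from (1).

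To prove (1), let $P_\beta$ be the standard parabolic subgroup attached to $\beta$. Let $C\subset X_{\vl}$ be the product of the closures of the $P_\beta$-orbits of the torus fixed points $\mu_i$. The stratum of $\beta$ is open and dense, and it lies in $K\cdot C$. Hence $K\cdot C=X_{\vl}$.

Let $h$ be a fundamental weight whose simple root is not in $R_\beta$. On $C$ we have $(A_i,h)\geq(\mu_i,h)$. It follows that every $\nu$ in the moment polytope satisfies $(\nu,h)\geq(\beta,h)$.

So the coefficients of $\nu-\beta$ on the simple roots outside $R_\beta$ are nonnegative. The rest of $\nu-\beta$ is dominant for $R_\beta$, so its coefficients are nonnegative too. Thus $\beta\in\conv(W\nu)$.

Now let $V_\nu$ be a component of the tensor product, with $\nu$ dominant. Then $\nu$ lies in the moment polytope. By the converse of Mazur's inequality, $V_\nu$ has a weight in $\xi+Q(R_\beta)$. Restricting to the Levi subgroup, we see that it has the weight $\xi$, since $\xi'$ is minuscule.
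\end{proof}

\begin{cl}
If $G$ has type $A$ or $D$, or more generally if $\beta$ is not orthogonal to a subsystem $E_6$, then $V_\xi$ is the least component of $V_{\lambda_1}\otimes V_{\lambda_2}\otimes V_{\lambda_3}$.
\end{cl}

\end{document}
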